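\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exem}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\V}{\mathcal V}
\newcommand{\KM}{\mathcal K^M}
\newcommand{\KW}{\mathcal K^{MW}}
\newcommand{\an}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Mennicke symbols and $K$-cohomology of noetherian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be any commutative noetherian ring of dimension $d\geq 2$. We prove that the universal Mennicke symbol $MS_{d+1}(R)$ is isomorphic to the Zariski cohomology group $H^d(R,\KM_{d+1})$, and that van der Kallen's group $Um_{d+1}(R)/E_{d+1}(R)$ is isomorphic to $H^d(R,\KW_{d+1})$. The ring need not be regular or reduced, and need not contain a field. We also obtain a version relative to an arbitrary ideal.
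\end{abstract}

\maketitle

\section*{Introduction}

Two abelian groups are attached to the unimodular rows of length $d+1$ over a noetherian ring $R$ of dimension $d\geq 2$. One is Suslin's universal Mennicke symbol $MS_{d+1}(R)$ (\cite{Su82}). The other is the universal weak Mennicke symbol $WMS_{d+1}(R)$, which van der Kallen identified with the orbit set $Um_{d+1}(R)/E_{d+1}(R)$ (\cite{vdK83}, \cite{vdK89}, \cite{vdK02}). For smooth algebras over a perfect field of characteristic different from $2$, Fasel described these groups as the top cohomology groups of the Milnor and Milnor--Witt $K$-theory sheaves (\cite{Fa15}, \cite{Fa11}). The purpose of this article is to remove all the hypotheses on the ring from these comparison theorems. We show in Theorem \ref{main} that
$$MS_{d+1}(R)\simeq H^d(R,\KM_{d+1})\quad\text{and}\quad Um_{d+1}(R)/E_{d+1}(R)\simeq H^d(R,\KW_{d+1})$$
for \emph{every} commutative noetherian ring $R$ of dimension $d\geq 2$. Singularities, nilpotents, mixed characteristic and finite residue fields are all allowed. Both isomorphisms send a row $(a_0,\ldots,a_d)$ to the \v Cech class of the symbol formed by its entries. We prove a relative version as well, and we check that the first isomorphism breaks down for rings of dimension $d+1$.

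For smooth algebras over a field, orbit sets of unimodular rows are now understood through $\A^1$-homotopy theory, by work of Morel \cite{Mo}, Asok--Hoyois--Wendt \cite{AHW2} and Lerbet \cite{Le}. The computations there rest on homotopy invariance and Gersten resolutions, and both fail for singular rings. Keshari and Sharma \cite{KeSh} extended some consequences of Fasel's theorem to singular affine algebras by means of Swan's Bertini theorem, without a cohomological description of the symbols. The closest result for general rings that we know is due to Schlichting \cite[Theorem 6.18]{Sch}: if all the residue fields of $R$ are infinite, an oriented projective module of rank $d$ has a free summand of rank one if and only if its Euler class in $H^d(R,\KW_d)$ is zero.

Our proof has two independent halves. For surjectivity, we use induction on the dimension and an approximation argument for symbols, in the spirit of the work of Kato and Saito \cite{KaSa} on top cohomology groups. For injectivity, we adapt an idea used by Schlichting for vector bundles in \cite[\S 6]{Sch}: a local-global principle forces a suitable part of the singular complex to satisfy Zariski descent over any ring. We do not compute the homotopy sheaves of the resulting space. We map into it a join of copies of the sheaf of units, and the relations of Milnor--Witt $K$-theory then have to be checked only at the generic points, where Morel's results over fields apply. In particular no homology stability is needed, which is why small residue fields cause no trouble.

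The paper is arranged as follows. Section \ref{symbols} contains the definitions, some identities between symbols, and the construction of the comparison maps. In Section \ref{generators} we find generators of $H^d(R,\KW_m)$ for all $m>d$. Injectivity is proved in Section \ref{homotopies}. The comparison theorem and its consequences are in Section \ref{comparison}.

\subsection*{Conventions}
Rings are commutative with unit. The letter $R$ denotes a noetherian ring of finite Krull dimension, and $X=\Spec R$. Sheaves and cohomology are taken in the Zariski topology, and $H^i(R,\F)=H^i(X,\F)$. The dimension of a point is the dimension of its closure. Rows of length $d+1$ are indexed by $0,\ldots,d$, and $e=(1,0,\ldots,0)$.

\section{Symbols and sheaves}\label{symbols}

We first introduce the groups to be compared, and then attach a cohomology class to every unimodular row.

\subsection{Mennicke symbols}
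Let $d\geq 2$. The abelian group $MS_{d+1}(R)$ is generated by symbols $ms(v)$, $v\in Um_{d+1}(R)$, which depend only on the orbit of $v$ under $E_{d+1}(R)$ and satisfy $ms(e)=0$ and
$$ms(xy,a)=ms(x,a)+ms(y,a)$$
whenever $(x,a)=(x,a_1,\ldots,a_d)$ and $(y,a)$ are unimodular. Imposing the last relation only when $x+y=1$ gives the group $WMS_{d+1}(R)$, with generators $wms(v)$. Thus $MS_{d+1}(R)=WMS_{d+1}(R)/N(R)$, where $N(R)$ is generated by the elements
$$\rho(x,y;a)=wms(xy,a)-wms(x,a)-wms(y,a).$$

\begin{thm}[van der Kallen]\label{vdk}
If $d\geq 2$ and $\dim R\leq d$, then $wms$ induces a bijection $Um_{d+1}(R)/E_{d+1}(R)\to WMS_{d+1}(R)$.
\end{thm}

\begin{proof}
This is \cite[Theorem 3.3]{vdK02}. When $\dim R<d$, both sides are trivial by Bass' stable range theorem.
\end{proof}

In this range, allowing non-abelian groups in the definitions would change nothing (\cite[Remark 3.4]{vdK02}).

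\subsection{Top cohomology}\label{top}
We say that a sheaf of abelian groups on $X$ has \emph{dimension $\leq c$} if its stalks vanish at all points of dimension $>c$.

\begin{lem}\label{vanish}
If $\F$ has dimension $\leq c$, then $H^i(X,\F)=0$ for $i>c$. Consequently $H^c$ is right exact on sheaves of dimension $\leq c$, and a morphism whose kernel has dimension $\leq c-1$ and whose cokernel has dimension $\leq c-2$ induces an isomorphism on $H^c$.
\end{lem}

\begin{proof}
The support of a section over an open set is locally closed, so it contains the generic points of its closure. Hence $\F$ is a filtered union of subsheaves supported on closed subsets of dimension $\leq c$. Cohomology on a noetherian space commutes with filtered colimits, and Grothendieck's vanishing theorem applies. The other assertions follow from the long exact sequences.
\end{proof}

Let $\V=(V_0,\ldots,V_d)$ be an open covering of $X$. Its alternating \v Cech complex stops in degree $d$, so every $s\in\F(V_0\cap\ldots\cap V_d)$ is a cocycle and has a class
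$$\cl_\V(s)\in H^d(X,\F).$$
This class is additive in $s$. It does not change if the $V_i$ are replaced by smaller open sets which still cover $X$. For $d\geq1$, it vanishes if $s$ extends to $\bigcap_{k\neq i}V_k$ for some $i$. If $a\in Um_{d+1}(R)$, we write $\cl_a$ for the class map of the covering $(D(a_0),\ldots,D(a_d))$.

\subsection{Milnor--Witt $K$-theory}\label{mw}
For a ring $A$, let $K_*^{MW}(A)$ be the graded ring with generators $[u]$, $u\in A^\times$, of degree $1$ and a central generator $\eta$ of degree $-1$, and with relations
$$[uv]=[u]+[v]+\eta[u][v],\qquad \eta(2+\eta[-1])=0,\qquad [u][1-u]=0,$$
the last one when $1-u\in A^\times$. Let $K_*^M(A)=K_*^{MW}(A)/\eta$. We denote by $\KW_m$ and $\KM_m$ the associated sheaves. Their stalks are the $K$-groups of the local rings. The first relation shows that $K_m^{MW}(A)$ is generated by the products $[u_1]\cdots[u_m]$ when $m\geq1$.

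Set $\an u=1+\eta[u]$ and $\epsilon=-\an{-1}$. The formal computation in \cite[Lemma 3.5]{Mo} is valid in any ring. It shows that $[1]=0$, that $u\mapsto\an u$ is multiplicative with central values, and that $[uv]=[u]+\an u[v]$. We obtain a cancellation rule:
\begin{equation}\label{cancel}
\text{if }[x][y]=0,\text{ then }[xz][y]=[z][y]\text{ and }[x][yz]=[x][z]\text{ for all }z\in A^\times.
\end{equation}

The next lemma is well known (compare \cite[\S 3.1]{Mo} and \cite[\S4]{Sch}).

\begin{lem}\label{minus}
If $A$ is local with infinite residue field, then $[u][-u]=0$ for all $u\in A^\times$. For any ring $A$, the identities
\begin{equation}\label{comm}
[v][u]=\epsilon[u][v],\qquad [u/v]=[uv]-[v^2]
\end{equation}
hold modulo the two-sided ideal generated by the elements $[w][-w]$.
\end{lem}

\begin{proof}
Put $q(u)=[u][-u]$ and $c(u,v)=[v][u]-\epsilon[u][v]$. Note that $(1+\an{-1})[-1]=[1]=0$. If $q(v)=0$, expanding $[-v]=[-1]+\an{-1}[v]$ gives $[v][v]=[v][-1]$. Using also $[-u]=[u]+\an u[-1]$, we then find
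\begin{equation}\label{q}
q(uv)=([u]+\an u[v])([-u]+\an{-u}[v])=q(u)+\an u c(u,v).
\end{equation}
Moreover $\eta[v^2]=\eta[v](2+\eta[-1])=0$, so $\an{v^2}=1$. This proves the second assertion.

If $1-u$ is a unit, then $[u][1-u^{-1}]=0$ because $[u]=-\an u[u^{-1}]$. Since $1-u=(1-u^{-1})(-u)$, rule (\ref{cancel}) gives $q(u)=0$. Let now $A$ be local with infinite residue field and let $u$ have residue class $1$. Choose units $v,x,y$ with $u=xy$ such that none of $v,x,y,xv,yv$ has residue class $1$. By (\ref{q}), $c(x,v)=c(y,v)=0$. Hence $c(u,v)=c(x,v)+\an xc(y,v)=0$, and $q(u)=q(uv)=0$.
\end{proof}

A point with finite residue field is closed. By Lemmas \ref{vanish} and \ref{minus}, the cohomology groups in degree $d\geq2$ are therefore unchanged if we add the relations $[u][-u]=0$ to the definition of $K_*^{MW}$. \emph{We do so from now on, and keep the same notation.} Then (\ref{comm}) holds in every ring.

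If $I$ is a proper ideal of a local ring $A$, then generators and relations lift from $A/I$ to $A$. It follows that $K_m^{MW}(A)\to K_m^{MW}(A/I)$ is onto, with kernel spanned by the elements $\alpha[u]$, where $\alpha\in K^{MW}_{m-1}(A)$ and $u\in1+I$. The same is true for $K_m^M$.

We need a Milnor--Witt form of the symbols of Dennis and Stein \cite{DS}.

\begin{lem}\label{ds}
Let $a,b\in A$ be such that $u=1-ab$ is a unit. Consider
\begin{align*}
s_1&=[u][b]&&\text{if }b\in A^\times,\\
s_2&=[u][a^{-1}]&&\text{if }a\in A^\times,\\
s_3&=\Big[\frac{u}{1-a}\Big]\Big[\frac{b-1}{1-a}\Big]&&\text{if }(1-a)(1-b)\in A^\times.
\end{align*}
Any two of these elements are equal when both are defined. In particular, the section $[u][b]$ of $\KW_2$ over $D(b)$ extends to $\Spec A$.
\end{lem}

\begin{proof}
We use (\ref{cancel}) repeatedly. If $a,b$ are units, then $[u][ab]=0$, whence $s_1=s_2$. Suppose that $s_3$ is defined. Put $p=u/(1-a)$ and $w=(1-b)/(1-a)$, so that
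$$s_3=[p][-w],\qquad 1-p=-aw,\qquad 1-p/w=-b/w,\qquad u=(1-b)p/w.$$
If $a$ is a unit, then $[p][-aw]=0$ and $[1-a][a^{-1}]=0$. Hence $s_3=[p][a^{-1}]=s_2$. If $b$ is a unit, the relations $[1-b][b]=0$, $[p/w][-b/w]=0$ and $[w][-w]=0$ give successively
$$s_1=[p/w][b]=[p/w][-w]=s_3.$$
The last assertion follows because $D(b)$, $D(a)$ and $D((1-a)(1-b))$ cover $\Spec A$.
\end{proof}

\begin{cor}\label{continuity}
Let $A$ be a local ring, $b_1,\ldots,b_l\in A$ and $b=b_1\cdots b_l$. If $u\in 1+bA$ is a unit, then $[u][b_1]\cdots[b_l]\in K_{l+1}^{MW}(A[1/b])$ comes from $K_{l+1}^{MW}(A)$.
\end{cor}

\begin{proof}
This is clear for $l=0$. Otherwise write $u=1-ab_1$ with $a\in b_2\cdots b_lA$. One of the three expressions of Lemma \ref{ds} for the pair $(a,b_1)$ is defined over $A$. It has the form $[u'][c]$ with $u',c\in A^\times$ and $u'\in1+aA$. Over $A[1/b]$ we get
$$[u][b_1]\cdots[b_l]=\epsilon[c][u'][b_2]\cdots[b_l],$$
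and we conclude by induction on $l$.
\end{proof}

\subsection{The class of a unimodular row}
For $a\in Um_{d+1}(R)$, set
$$\phi(a)=\cl_a([a_0][a_1]\cdots[a_d])\in H^d(R,\KW_{d+1}),$$
and let $\psi(a)$ be the image of $\phi(a)$ in $H^d(R,\KM_{d+1})$. These classes are natural in $R$.

\begin{prop}\label{maps}
For $d\geq2$, the maps $\phi$ and $\psi$ induce homomorphisms
$$\Phi:WMS_{d+1}(R)\to H^d(R,\KW_{d+1}),\qquad \Psi:MS_{d+1}(R)\to H^d(R,\KM_{d+1}).$$
Moreover,
\begin{equation}\label{relator}
\Phi(\rho(x,y;a))=\cl_{(xy,a)}(\eta[x][y][a_1]\cdots[a_d]).
\end{equation}
\end{prop}

\begin{proof}
Clearly $\phi(e)=0$. Let $a'$ be obtained from $a$ by replacing $a_j$ with $a_j'=a_j+\lambda a_i$, where $i\neq j$. The open sets $V_j=D(a_ja_j')$ and $V_k=D(a_k)$, $k\neq j$, form a covering $\V$ on which both $\phi(a)$ and $\phi(a')$ can be computed. On $V_j$, the function $u=1+\lambda a_i/a_j$ is a unit and $[a_j']-[a_j]=\an{a_j}[u]$. Thus, for some integer $t$,
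$$\phi(a')-\phi(a)=\cl_\V\Big(\epsilon^t\an{a_j}[u][a_i]\prod_{k\neq i,j}[a_k]\Big).$$
By Lemma \ref{ds}, this section extends to $\bigcap_{k\neq i}V_k$. Hence $\phi(a')=\phi(a)$.

Computing the three classes on the covering attached to $(xy,a)$, we see that $\phi(xy,a)-\phi(x,a)-\phi(y,a)$ is the right-hand side of (\ref{relator}). It is zero if $x+y=1$, and its image in $H^d(R,\KM_{d+1})$ is always zero.
\end{proof}

\section{Generators of the top cohomology}\label{generators}

The goal of this section is the following theorem. The case $r=1$ will give the surjectivity of $\Phi$, and the case $r=2$ will account for the Mennicke relations.

\begin{thm}\label{gen}
Let $d\geq0$, $r\geq1$ and $\dim R\leq d$. Then $H^d(R,\KW_{d+r})$ is generated by the classes
$$\cl_{(u_1\cdots u_r,a_1,\ldots,a_d)}([u_1]\cdots[u_r][a_1]\cdots[a_d]),$$
where $(u_1\cdots u_r,a_1,\ldots,a_d)$ is unimodular.
\end{thm}

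We call such classes \emph{standard}. If $d=0$, then $R$ is a finite product of local rings. A symbol in one factor extends by the unit $1$ in the other factors, so the theorem holds. We now fix $d\geq1$ and set $m=d+r$.

\subsection{Gysin maps}
Let $\Sigma$ be the finite set of points of dimension $d$, and let $S$ be the complement in $R$ of the union of these minimal primes. Then $S^{-1}R=\prod_{\xi\in\Sigma}R_\xi$, and $\dim R/f\leq d-1$ for $f\in S$. Consider the flasque sheaf
$$\M(V)=\bigoplus_{\xi\in\Sigma\cap V}K_m^{MW}(R_\xi).$$
The natural map $\KW_m\to\M$ is bijective on the stalks at $\Sigma$. So its kernel and its cokernel $\Q$ have dimension $\leq d-1$. By Lemma \ref{vanish}, its image has the same $H^d$ as $\KW_m$, and we get an exact sequence
\begin{equation}\label{boundary}
H^{d-1}(X,\M)\to H^{d-1}(X,\Q)\xrightarrow{\ \partial\ }H^d(X,\KW_m)\to0.
\end{equation}

Let $f\in S$ and let $i:\Spec R/f\to X$ be the inclusion. Consider the morphism $\KW_{m-1}\to\Q$ given by $\alpha\mapsto\alpha[f]$. It is zero on $D(f)$. At a point $x\in V(f)$, it kills the elements $\beta[u]$ with $u\in1+f\OO_x$, by Corollary \ref{continuity}. It therefore factors through a morphism
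$$\gamma_f:i_*\KW_{m-1,\Spec R/f}\to\Q.$$

\begin{lem}\label{gysin}
Up to sign, $\partial\gamma_f:H^{d-1}(R/f,\KW_{m-1})\to H^d(R,\KW_m)$ sends standard classes to standard classes.
\end{lem}

\begin{proof}
Lift the entries of a standard class to $u_1,\ldots,u_r,a_1,\ldots,a_{d-1}\in R$. Then $(u_1\cdots u_r,a_1,\ldots,a_{d-1},f)$ is unimodular. On the associated covering, consider the $(d-1)$-cochain of $\M$ equal to
$$s=[u_1]\cdots[u_r][a_1]\cdots[a_{d-1}][f]$$
on the intersection of the first $d$ open sets, and to $0$ on the other intersections. Its image in $\Q$ is a cocycle which represents the image under $\gamma_f$ of the given class. Its coboundary is $(-1)^ds$.
\end{proof}

Let $\Q'$ be the quotient of $\Q$ by the images of all the $\gamma_f$, $f\in S$.

\subsection{A moving lemma}

\begin{lem}\label{moving}
Let $y$ be a point of dimension $d-1$. Then $\Q'_y$ is generated by germs of global sections of $\M$ whose image in $\Q'_z$ is zero for every point $z\neq y$ of dimension $d-1$.
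\end{lem}

\begin{proof}
The group $\M(X)$ surjects onto $\Q'_y$ and is generated by symbols in units of $S^{-1}R$. By (\ref{comm}), it is generated by symbols $[b_1]\cdots[b_m]$ with $b_j\in S$. Fix such a symbol and an index $i$. Put $b=b_1\cdots b_m$, let $\mathfrak p$ be the prime ideal $y$, and let $A=R_{\mathfrak p}$.

Since $\dim R/b\leq d-1$, a prime of dimension $d-1$ containing $b$ is minimal over $b$. This has two consequences. First, $\mathfrak p^NA\subset b^2\mathfrak pA$ for some $N$. Second, the set $P$ consisting of $\Sigma$ and of the points $z\neq y$ of dimension $d-1$ in $V(b)$ is finite. No prime in $P$ contains $\mathfrak p^N$. By prime avoidance for cosets (\cite[Theorem 124]{Kap}), there is $b_i'\in b_i+\mathfrak p^N$ lying in no prime of $P$.

In $A$ we have $b_i'=b_iu$ with $u\in1+b\mathfrak pA$. Replacing $b_i$ with $b_i'$ changes the germ of our symbol in $\M_y$ by
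$$\epsilon^{i-1}\an{b_i}[u]\prod_{j\neq i}[b_j]=\epsilon^{i-1}\Big([u]\prod_{j\neq i}[b_j]+\eta[u][b_i]\prod_{j\neq i}[b_j]\Big).$$
Both terms come from $K_m^{MW}(A)$ by Corollary \ref{continuity}. So the germ in $\Q'_y$ is unchanged.

We perform this replacement for $i=1,\ldots,m$ in turn, each time starting from the current symbol. In the end, at most one entry $b_j'$ vanishes at any given point $z\neq y$ of dimension $d-1$. By (\ref{comm}), the germ of the final symbol at $z$ has the form $\alpha[b_j']$ with $\alpha\in K_{m-1}^{MW}(\OO_z)$. It is therefore zero in $\Q'_z$.
\end{proof}

\begin{lem}\label{rest}
The map $H^{d-1}(X,\M)\to H^{d-1}(X,\Q')$ is surjective.
\end{lem}

\begin{proof}
Let $s$ run through the images in $\Q'(X)$ of the sections given by Lemma \ref{moving}, for all $y$. We discard those with zero germ at $y$. The support $Z_s$ of $s$ is closed, and it is the union of $\overline{\{y\}}$ and a closed set of dimension $\leq d-2$. If $\Z_{Z_s}$ is the constant sheaf on $Z_s$, we obtain a morphism $\bigoplus_s\Z_{Z_s}\to\Q'$ whose cokernel has dimension $\leq d-2$. By Lemma \ref{vanish}, it is surjective on $H^{d-1}$, and
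$$H^{d-1}(Z_s,\Z)=H^{d-1}(\overline{\{y\}},\Z).$$
A constant sheaf on an irreducible space is flasque, so $H^{d-1}(X,\Q')=0$ if $d\geq2$. If $d=1$, we find that $H^0(X,\Q')$ is generated by the sections $s$, which lift to $\M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
We argue by induction on $d$. By Lemma \ref{vanish}, the sequence
$$\bigoplus_{f\in S}H^{d-1}(R/f,\KW_{m-1})\to H^{d-1}(X,\Q)\to H^{d-1}(X,\Q')\to0$$
is exact. Lemma \ref{rest} and (\ref{boundary}) then show that $H^d(R,\KW_m)$ is the sum of the images of the maps $\partial\gamma_f$. The induction hypothesis and Lemma \ref{gysin} finish the proof.
\end{proof}

\section{Elementary homotopies}\label{homotopies}

In this section we show that $\phi(a)$ determines the orbit of $a$. We assume throughout that $d\geq2$ and $\dim R\leq d$, and we put $n=d+1$.

\subsection{Simplicial presheaves}
We use the homotopy theory of simplicial presheaves on the topological space $X$, in which weak equivalences are defined on stalks (\cite{BG}, \cite{Ja}). We write $[X,Y]$ for the set of morphisms from the final presheaf to $Y$ in the homotopy category, and $\underline\pi_iY$ for the homotopy sheaves of a pointed presheaf $Y$. Two known facts will be needed.

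\begin{enumerate}
\item[(A)] Suppose that $Y(\emptyset)$ is contractible and that, for every affine open $\Spec A\subset X$ and all comaximal $f,g\in A$, the square formed by $Y(A)$, $Y(A_f)$, $Y(A_g)$ and $Y(A_{fg})$ is homotopy cartesian. Then $\pi_0Y(X)\to[X,Y]$ is bijective. This is the affine Brown--Gersten theorem (\cite[Appendix]{Sch}; see also \cite[Theorem 3.3.4]{AHW1}).
\item[(B)] If $Y$ is pointed with $(d-1)$-connected stalks, then pulling back the fundamental class gives a natural bijection $[X,Y]\to H^d(X,\underline\pi_dY)$. This is obstruction theory in the Postnikov tower of $Y$ (\cite{BG}, \cite{Ja}), since $H^i(X,-)=0$ for $i>d$.
\end{enumerate}

\subsection{A Zariski model for the orbit set}
Let $A[\Delta^q]=A[t_0,\ldots,t_q]/(\sum t_i-1)$. For $V\subset X$ open, let $U_q(V)$ be the set of rows $v\in\OO(V)[\Delta^q]^n$ such that
$$v\in e\cdot E_n(\OO_x[\Delta^q])\quad\text{for all }x\in V.$$
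This defines a simplicial sheaf $U$, pointed by $e$. A row which has an invertible entry in $\OO_x[\Delta^q]$ for each $x\in V$ belongs to $U_q(V)$.

We recall two forms of Suslin's local-global principle. They hold for any ring $A$, since $n\geq3$.
\begin{enumerate}
\item[(S1)] If $\alpha(T)\in E_n(A_f[T])$ and $\alpha(0)=1$, then $\alpha(f^NT)$ comes from $E_n(A[T])$ for all large $N$ (\cite[\S3]{Su77}).
\item[(S2)] If $v\in Um_n(A[T])$ lies in $v(0)E_n(A_{\mathfrak m}[T])$ for every maximal ideal $\mathfrak m$, then it lies in $v(0)E_n(A[T])$ (\cite[Theorem 2.3]{Rao}).
\end{enumerate}
Let $G(A)$ be the simplicial group $E_n(A[\Delta^\bullet])$. It is connected.

\begin{lem}\label{orbits}
For $\Spec A\subset X$ open, $U(A)$ is the disjoint union of the orbits $vG(A)$, where $v$ runs through representatives of $Um_n(A)/E_n(A)$. In particular $\pi_0U(A)=Um_n(A)/E_n(A)$.
\end{lem}

\begin{proof}
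These orbits lie in $U(A)$, and evaluation at a vertex shows that they are disjoint. Conversely, let $v\in U_q(A)$. Write $B=A[\Delta^q]=A[t_1,\ldots,t_q]$. The row $v(Tt_1,\ldots,Tt_q)\in Um_n(B[T])$ satisfies the hypothesis of (S2) over $B$. Setting $T=1$ gives $v\in v(0)E_n(B)$.
\end{proof}

This gives a quick proof of the following classical fact.

\begin{cor}\label{nil}
The map $Um_n(R)/E_n(R)\to Um_n(R_{red})/E_n(R_{red})$ is bijective.
\end{cor}

\begin{proof}
Unimodular rows and elementary matrices lift. If two unimodular rows $a,b$ agree in $R_{red}$, then $t_0a+t_1b$ has an invertible entry in each $\OO_x[\Delta^1]$. It is thus an edge of $U(R)$ joining $a$ and $b$.
\end{proof}

\begin{prop}\label{represent}
The natural map $Um_n(R)/E_n(R)\to[X,U]$ is bijective.
\end{prop}

\begin{proof}
We check the hypothesis of (A). Write $U_1,U_2,U_{12}$ and $G_1,G_2,G_{12}$ for the values of $U$ and $G$ on $A_f,A_g,A_{fg}$. Let $\Gamma=G_1\times G_2$ act on $G_{12}$ by $\alpha\cdot(\alpha_1,\alpha_2)=\alpha_1^{-1}\alpha\alpha_2$.

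This action is transitive in each degree. Indeed, let $B=A[\Delta^q]$ and $\alpha\in E_n(B_{fg})$. Choose $\alpha(T)\in E_n(B_{fg}[T])$ with $\alpha(0)=1$ and $\alpha(1)=\alpha$, and put $\beta(T)=\alpha(1)\alpha(1-T)^{-1}$. For large $N$, write $1=cf^N+c'g^N$. Then $\alpha=\beta(c'g^N)\alpha(cf^N)$. By (S1), the first factor comes from $E_n(B_f)$ and the second from $E_n(B_g)$.

Let $Z=\{(v_1,\alpha,v_2)\in U_1\times G_{12}\times U_2: v_1\alpha=v_2\text{ in }U_{12}\}$. Since $U$ is a sheaf, the three squares below are cartesian:
$$\xymatrix{U(A)\ar[r]\ar[d]&Z\ar[r]\ar[d]&U_1\times U_2\ar[d]\\
U_{12}\ar[r]\ar[d]&U_{12}\times G_{12}\ar[r]^-\mu\ar[d]&U_{12}\times U_{12}\\
\{1\}\ar[r]&G_{12}&}$$
Here $\mu(v,\alpha)=(v,v\alpha)$. Recall that if $H\subset H'$ are simplicial subgroups of a simplicial group $L$, then $H\backslash L\to H'\backslash L$ is a Kan fibration. The restriction of $\mu$ to $vG_{12}\times G_{12}$ is a map of this type onto $vG_{12}\times vG_{12}$, with $L=G_{12}\times G_{12}$. By Lemma \ref{orbits}, $\mu$ is a Kan fibration, so the right square is homotopy cartesian. The lower square is obviously homotopy cartesian.

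The group $\Gamma$ acts on $Z$, and $Z\to G_{12}$ is equivariant. By transitivity, the orbit map $\Gamma\to G_{12}$ of $1$ is a Kan fibration. The pull-back of $Z\to G_{12}$ along this map is isomorphic to the projection $U(A)\times\Gamma\to\Gamma$, via $(z,\gamma)\mapsto(z\gamma^{-1},\gamma)$. Hence $U(A)$ is the homotopy fibre of $Z\to G_{12}$ over $1$.

It follows that the upper left square is homotopy cartesian, and therefore so is the upper rectangle. The bottom arrow of that rectangle is the diagonal of $U_{12}$. Thus $U(A)$ is the homotopy pull-back of $U_1\to U_{12}\leftarrow U_2$, as required.
\end{proof}

\subsection{Joins of units}
For $V\subset X$ open, let $J(V)$ be the join of $d+1$ copies of the discrete set $\OO(V)^\times$. A simplex of this simplicial complex is a family $(u_i)_{i\in I}$ of units, where $\emptyset\neq I\subset\{0,\ldots,d\}$. We view $J$ as a simplicial presheaf by barycentric subdivision, that is, by taking the nerve of the poset of simplices. The base point is given by $I=\{0\}$ and $u_0=1$.

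Each $J(V)$ is $(d-1)$-connected. Let $\mathcal T$ be the sheaf associated to
$$V\mapsto\big(\Z[\OO(V)^\times]/\Z\cdot1\big)^{\otimes(d+1)}.$$
It is the reduced free abelian sheaf on $(\OO^\times)^{\wedge(d+1)}$. The oriented chain complex of the join is the shifted tensor product of $d+1$ augmented complexes $\Z[\OO^\times]\to\Z$, with the augmentation removed. Its top term is $\Z[\OO^\times]^{\otimes(d+1)}$, and the projection of this term onto $\mathcal T$ is an isomorphism on the cycles. By the Hurewicz theorem, it identifies $\underline\pi_dJ$ with $\mathcal T$. Viewed as a $d$-cocycle, this projection is the fundamental class of $J$.

To a simplex $\sigma=(u_i)_{i\in I}$ we attach the row $v_\sigma$ with entries $u_i$ for $i\in I$ and $0$ elsewhere. We define a pointed morphism
$$j:J\to U,\qquad(\sigma_0\subset\ldots\subset\sigma_q)\mapsto t_0v_{\sigma_0}+\ldots+t_qv_{\sigma_q}.$$
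This row does lie in $U_q$, because its entries indexed by $\sigma_0$ are constant units. We also have the epimorphism
$$\kappa:\mathcal T\to\KW_{d+1},\qquad u_0\otimes\cdots\otimes u_d\mapsto[u_0]\cdots[u_d].$$

\begin{lem}\label{field}
If $\OO_x$ is a field, then $j_*:\mathcal T_x\to(\underline\pi_dU)_x$ vanishes on the kernel of $\kappa_x$.
\end{lem}

\begin{proof}
Let $F=\OO_x$. By Suslin's theorem \cite{Su77}, $E_n(F[\Delta^q])$ is transitive on $Um_n(F[\Delta^q])$. So $U_x=Um_n(F[\Delta^\bullet])$, and the assertion concerns only the field $F$. It is compatible with filtered colimits. We may thus assume that $F$ is the function field of a smooth affine variety over its prime field $k$, which is perfect.

The definitions of $J$ and $j$ make sense on all smooth $k$-schemes, and give a pointed morphism from $J$ to the singular complex of $\A^n\setminus0$. We get a morphism of pointed sheaves
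$$\mathbb G_m^{\wedge n}\to\pi_d^{\A^1}(\A^n\setminus0).$$
The target is a strongly $\A^1$-invariant sheaf of abelian groups (\cite[\S 6.1]{Mo}). By \cite[Theorem 3.37]{Mo}, the symbol map from $\mathbb G_m^{\wedge n}$ to the unramified Milnor--Witt sheaf is universal among pointed morphisms to such sheaves. (For finite $k$, these results use \cite{HK}.) The composite
$$\mathcal T(F)\xrightarrow{j_*}\pi_d\big(Um_n(F[\Delta^\bullet])\big)\to\pi_d^{\A^1}(\A^n\setminus0)(F)$$
therefore factors through $\kappa$. Finally, the singular complex of $\A^n\setminus0$ computes its $\A^1$-homotopy type on smooth affine $k$-schemes (\cite[\S4.2]{AHW2}). Hence the second arrow is bijective.
\end{proof}

\begin{prop}\label{inj}
If $a,b\in Um_{d+1}(R)$ satisfy $\phi(a)=\phi(b)$, then $b\in aE_{d+1}(R)$.
\end{prop}

\begin{proof}
By Corollary \ref{nil} we may assume that $R$ is reduced. Let $U'\to U$ be the $(d-1)$-connected cover of the component of the base point, formed functorially on each open set. Using (B) and Proposition \ref{represent}, we define
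$$\theta:H^d(X,\underline\pi_dU)\simeq[X,U']\to[X,U]\simeq Um_n(R)/E_n(R).$$
Set $\tau(a)=\cl_a(a_0\otimes\cdots\otimes a_d)\in H^d(X,\mathcal T)$. We claim that $\theta(j_*\tau(a))$ is the orbit of $a$.

Let $C_a(V)\subset J(V)$ be the subcomplex of the simplices $(a_i)_{i\in I}$ such that $a_i$ is invertible on $V$ for all $i\in I$. Each stalk of $C_a$ is a nonempty simplex, so $C_a$ is weakly equivalent to the final presheaf. The inclusion thus defines an element $c_a\in[X,J]$. The sheafified oriented chain complex of $C_a$ is the alternating \v Cech resolution
$$0\to\Z_{D(a_0\cdots a_d)}\to\ldots\to\bigoplus_i\Z_{D(a_i)}$$
of the constant sheaf $\Z$, where the sheaves are extended by zero. The fundamental class of $J$ restricts to the cocycle $a_0\otimes\cdots\otimes a_d$. Hence $c_a$ corresponds to $\tau(a)$ under (B). (A sign depending only on $d$ may be absorbed in the identification $\underline\pi_dJ\simeq\mathcal T$.) Since $J$ is its own $(d-1)$-connected cover, naturality of (B) shows that $\theta(j_*\tau(a))$ is the class of $j|_{C_a}$.

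Now $j|_{C_a}$ is homotopic to the constant map with value $a$. To see this, send the vertices $(\sigma,0)$ and $(\sigma,1)$ of $C_a\times\Delta^1$ to $v_\sigma$ and $a$ respectively, and extend linearly to all simplices. On a simplex lying over $\sigma_0\subset\ldots\subset\sigma_q$, the entries indexed by $\sigma_0$ are the constant units $a_i$. So the homotopy takes values in $U$, and the claim is proved.

Let $\mathcal N=\ker\kappa$. Since $\kappa\tau=\phi$, the difference $\tau(a)-\tau(b)$ comes from $H^d(X,\mathcal N)$. The local rings at the points of dimension $d$ are fields. By Lemma \ref{field}, the image of $\mathcal N$ in $\underline\pi_dU$ has dimension $\leq d-1$, so its $H^d$ vanishes. Hence $j_*\tau(a)=j_*\tau(b)$, and we apply $\theta$.
\end{proof}

\section{Comparison theorems}\label{comparison}

We now put the two halves together, and then discuss normal rings, ideals and the bound on the dimension.

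\subsection{The absolute case}

\begin{thm}\label{main}
Let $d\geq2$ and let $R$ be a commutative noetherian ring of dimension at most $d$. Then
$$\Phi:Um_{d+1}(R)/E_{d+1}(R)=WMS_{d+1}(R)\to H^d(R,\KW_{d+1})$$
and
$$\Psi:MS_{d+1}(R)\to H^d(R,\KM_{d+1})$$
are isomorphisms.
\end{thm}

\begin{proof}
The map $\Phi$ is injective by Theorem \ref{vdk} and Proposition \ref{inj}. It is surjective by Theorem \ref{gen} with $r=1$. By Lemma \ref{vanish}, the sequence
$$H^d(R,\KW_{d+2})\xrightarrow{\ \eta\ }H^d(R,\KW_{d+1})\to H^d(R,\KM_{d+1})\to0$$
is exact. Theorem \ref{gen} with $r=2$ and formula (\ref{relator}) show that the image of $\eta$ is $\Phi(N(R))$. Hence $\Psi$ is an isomorphism.
\end{proof}

\begin{cor}
If $R$ is noetherian of odd dimension $d\geq3$, then $\psi$ induces a bijection
$$Um_{d+1}(R)/(SL_{d+1}(R)\cap E(R))\simeq H^d(R,\KM_{d+1}).$$
\end{cor}

\begin{proof}
For odd $d$, van der Kallen \cite{vdK83} identifies the left-hand side with $MS_{d+1}(R)$.
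\end{proof}

The sheaf used in \cite{Fa15} is the unramified sheaf $\mathcal K^{ur}_{d+1}$. Its sections over a nonempty open set $V$ are the elements of $K_{d+1}^M$ of the fraction field whose residues vanish at all points of $V$ of codimension $1$. This definition makes sense for normal domains, so the next result contains the comparison theorem of \cite{Fa15}.

\begin{cor}\label{normal}
Let $R$ be a normal noetherian domain of dimension $d\geq2$. Then $MS_{d+1}(R)\simeq H^d(R,\mathcal K^{ur}_{d+1})$. Suppose moreover that $R$ is excellent, regular and contains a field, or that $R$ is smooth over an excellent Dedekind domain. Then there is an exact sequence
$$\bigoplus_{y\in X^{(d-1)}}K_2(k(y))\to\bigoplus_{x\in X^{(d)}}k(x)^\times\to MS_{d+1}(R)\to0,$$
whose first map is given by the tame symbols.
\end{cor}

\begin{proof}
The map $\KM_{d+1}\to\mathcal K_{d+1}^{ur}$ is bijective at the generic point. It is surjective at the points of codimension $1$, since the kernel of the residue map of a discrete valuation is generated by symbols of units (\cite[Chapter I, \S4]{BT}). Lemma \ref{vanish} and Theorem \ref{main} give the first assertion. Under the additional hypotheses, the Gersten complex is a flasque resolution of $\mathcal K_{d+1}^{ur}$, by \cite[Proposition 10]{Ke} and \cite[Theorem 1.1]{Lu}.
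\end{proof}

\subsection{The relative case}
Let $I\subset R$ be an ideal. We denote by $Um_{d+1}(R,I)$ the set of unimodular rows congruent to $e$ modulo $I$. Let $E_{d+1}(R,I)$ be the normal subgroup of $E_{d+1}(R)$ generated by the elementary matrices with parameter in $I$. Let $\KW_{d+1}(I)$ and $\KM_{d+1}(I)$ be the kernels of restriction to $\Spec R/I$. For $a\in Um_{d+1}(R,I)$, the open set $D(a_0\cdots a_d)$ does not meet $V(I)$. The cocycle defining $\phi(a)$ thus defines a class $\phi_I(a)\in H^d(R,\KW_{d+1}(I))$.

\begin{thm}\label{relative}
Let $d\geq2$, let $R$ be noetherian of dimension at most $d$, and let $I$ be any ideal. Then $\phi_I$ induces a bijection
$$Um_{d+1}(R,I)/E_{d+1}(R,I)\simeq H^d(R,\KW_{d+1}(I)).$$
The group $H^d(R,\KM_{d+1}(I))$ is the quotient of this group by the Mennicke relators $\phi_I(xy,a)-\phi_I(x,a)-\phi_I(y,a)$, where $(x,a),(y,a)\in Um_{d+1}(R,I)$.
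\end{thm}

\begin{proof}
We drop the index $d+1$ and write $W(R,I)$ for the relative orbit set. Consider the double ring $B=R\times_{R/I}R$, with projections $p_1,p_2$ and diagonal $\delta:R\to B$. It is finite over $R$, hence noetherian of dimension $\leq d$. Since $\delta$ splits $p_1$, the group $E(B)$ is the semidirect product of $E(B,0\times I)=\{1\}\times E(R,I)$ and $\delta E(R)$. Thus $v\mapsto(e,v)$ identifies $W(R,I)$ with the kernel of $p_1:WMS(B)\to WMS(R)$.

The scheme $\Spec B$ is the union of two closed copies $X_1,X_2$ of $X$ meeting along $V(I)$. Let $\mathcal L$ be the kernel of the restriction of $\KW$ from $\Spec B$ to $X_1$. The corresponding long exact sequence is split by $\delta$, so Theorem \ref{main} gives $W(R,I)\simeq H^d(B,\mathcal L)$.

The sheaf $\mathcal L$ is supported on $X_2$, and $p_2$ induces a map $\mathcal L\to\KW(I)$. This map is bijective outside $V(I)$. It is surjective everywhere, by the description of the kernels in Section \ref{mw}. Hence $\phi_I$ is well defined on $W(R,I)$ and surjective. If $R$ is reduced, then $I_\xi=0$ at every generic point $\xi$ of $X$ lying in $V(I)$, so $\mathcal L_\xi=0$. In this case $\phi_I$ is bijective by Lemma \ref{vanish}. In general, Corollary \ref{nil} applied to $B$ shows that $W(R,I)$ injects into $W(R_{red},IR_{red})$. So $\phi_I$ is always injective.

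The map $H^d(R,\KW(I))\to H^d(R,\KM(I))$ is onto and kills the Mennicke relators. It remains to show that they generate its kernel. Let $\Spec R'$ be the reduced closure of $X\setminus V(I)$. The map $W(R,I)\to W(R',IR')$ is injective. Indeed, we have just seen this for the passage to $R_{red}$, and for reduced $R$ the map of relative sheaves is onto and bijective at the generic points. Mennicke relators lift from $(R',IR')$ to $(R,I)$, because a row congruent to $e$ modulo $I$ is unimodular as soon as it is so over $R'$. We may therefore assume that $R$ is reduced and $\dim R/I<d$.

The argument above, applied to $\KM$, now identifies $H^d(R,\KM(I))$ with the kernel of $p_1:MS(B)\to MS(R)$. So the kernel we want is $\pi(N(B))$, where $\pi$ is the projector $1-\delta p_1$ of $WMS(B)$.

Let $\rho(x,y;a)$ be a generator of $N(B)$. We normalize it modulo $I\times I$, by the procedure of \cite{GR} and \cite{KeSh}. As $\dim R/I<d$, adding multiples of $xy$ to the $a_i$ makes $a$ unimodular modulo $I\times I$. Adding combinations of the $a_i$ to $x$ and $y$ then gives $x\equiv y\equiv1$. Adding multiples of $xy$ to the $a_i$ once more gives $a\equiv0$. None of the three orbits has changed, and each of the three rows is now a pair $(v,w)$ with $v,w\in Um(R,I)$.

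For such a pair we have
$$wms(v,w)=wms(v,e)+wms(e,w).$$
Indeed, the cocycle defining $\phi(v,w)$ is the sum of two cocycles, with values in the extensions by zero of $\KW$ from $X_1\setminus V(I)$ and from $X_2\setminus V(I)$. The class of the $k$-th one involves only the trace of the covering on $X_k$. The two classes are therefore $\phi(v,e)$ and $\phi(e,w)$, and Theorem \ref{main} applies. It follows that
$$\pi(wms(v,w))=wms(v,w)-wms(v,v)=wms(e,w)-wms(e,v).$$
Hence $\pi(\rho(x,y;a))$ is the difference of two Mennicke relators of $(R,I)$.
\end{proof}

\subsection{About the dimension}
The bound $\dim R\leq d$ in Theorem \ref{main} cannot be relaxed for any $d\geq2$, even for smooth algebras.

\begin{exem}
Let $Y\subset\mathbb P^2_\R$ be the complement of the conic $x^2+y^2+z^2=0$, and let $S$ be the real sphere $x_1^2+\ldots+x_d^2=1$. Then $X=Y\times S=\Spec R$ is smooth of dimension $d+1$. We claim that $\Psi:MS_{d+1}(R)\to H^d(R,\KM_{d+1})$ is not surjective.

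Send a symbol to the characteristic function of the set of real points where all its entries are negative. This defines maps $s:H^i(X,\KM_m)\to H^i(X(\R),\Z/2)$, compatible with products. For any row $a$, the class $s\psi(a)$ is represented by a \v Cech $d$-cochain on a covering with $d+1$ members. Such a cochain lifts to an integral cochain, which is automatically a cocycle. Hence $Sq^1$ vanishes on the image of $s\Psi$.

On the other hand, the class $h\in H^1(Y,\KM_1)$ of $\OO(1)$ maps to the generator $w$ of $H^1(\R\mathbb P^2,\Z/2)$. The class $\sigma=\psi(x_1,\ldots,x_d)\in H^{d-1}(S,\KM_d)$ maps to the generator of $H^{d-1}(S(\R),\Z/2)$, since its cocycle is dual to one facet of the cross-polytope. Thus $Sq^1s(h\times\sigma)=w^2\times s(\sigma)\neq0$, and $h\times\sigma$ is not in the image of $\Psi$.
\end{exem}

\end{document}
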